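\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\CC{\mathcal{C}}
\def\HH{\mathrm{H}}
\def\II{\mathrm{I}}
\def\TT{\mathsf{T}}

\begin{document}

\title{\textbf{Sharp convergence of Schr\"odinger means for H\"older continuous data and related generalizations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For compactly supported $f\in C^\alpha(\R)$, we show that the Schr\"odinger means $e^{it\Delta}f$ converge to $f$ almost everywhere if $\alpha>1/6$, and may diverge at every point of an interval if $\alpha<1/6$. Apart from the endpoint, this closes the gap between the exponents $1/8$ and $1/4$ in Carleson's original problem. The method also gives the critical H\"older exponent for sequences of times, and the critical regularity for $L^p(\R)$ bounds on the maximal function for all $2\le p<\infty$.
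\end{abstract}

\section{Introduction}

The free Schr\"odinger equation on the line,
\begin{equation}
i\partial_tu-\Delta u=0,\qquad u(x,0)=f(x),
\end{equation}
is solved by
\begin{equation}
e^{it\Delta}f(x):=\frac1{2\pi}\int_\R e^{ix\xi+it\xi^2}\hat f(\xi)\,d\xi .
\end{equation}
Carleson \cite{C} asked how smooth $f$ must be in order that $e^{it\Delta}f\to f$ almost everywhere as $t\to0$. He posed the question for compactly supported H\"older continuous functions, and showed that an exponent $\alpha>1/4$ suffices while $\alpha<1/8$ does not. Most later work concerns the Sobolev spaces $H^s$. On the line the condition is $s\ge1/4$, by \cite{C} and Dahlberg-Kenig \cite{DK}. In $\R^N$ the critical exponent is $\frac N{2(N+1)}$, by Bourgain \cite{B}, Du-Guth-Li \cite{DGL} and Du-Zhang \cite{DZ}. Recently Pan-Sun-Tan \cite{PST} found the critical exponent for $W^{s,p}(\R)$ when $1\le p\le2$.

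These results do not answer the question for H\"older data. The example in \cite{DK} is built from single wave packets. Such a packet sweeps out a long interval, but its amplitude does not grow, so it is no obstruction in $C^\alpha$. To our knowledge the critical H\"older exponent has remained unknown, and the purpose of this article is to determine it. We begin with this result, and then turn to sequences of times and to global maximal estimates.

\subsection{Convergence for H\"older continuous data}

\begin{thm}\label{main}
If $f\in C^\alpha(\R)$ has compact support and $\alpha>1/6$, then
\[
\lim_{t\to0^+}e^{it\Delta}f(x)=f(x)\qquad\text{for a.e. }x\in\R .
\]
\end{thm}

Such a function lies in $W^{s,3}(\R)$ for every $s<\alpha$. The relevant maximal estimate is the following.

\begin{thm}\label{max}
Let $A\ge1$ and $s>1/6$. If $f\in W^{s,3}(\R)$ is supported in $[-A,A]$, then
\begin{equation}
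\Big\|\sup_{0<t<1}|e^{it\Delta}f|\Big\|_{L^3(-A,A)}\le C_{A,s}\|f\|_{W^{s,3}(\R)} .
\end{equation}
\end{thm}

The exponent cannot be lowered, even along the times $1/n$.

\begin{thm}\label{counter}
There is a compactly supported $f$, belonging to $C^\alpha(\R)$ for every $\alpha<1/6$, such that $\limsup_{n\to\infty}|e^{i\Delta/n}f(x)|=\infty$ for every $x\in[-1,1]$.
\end{thm}

\begin{rem}
Thus $1/6$ is also the critical exponent for compactly supported data in $W^{s,p}(\R)$, for every $p\ge3$. We do not decide the endpoint $\alpha=1/6$.
\end{rem}

We now outline the proof of Theorem \ref{max}. Its first step resembles the short-time method of Li-Wang-Yan \cite{LWY}; see also Dimou-Seeger \cite{DS} and Cho-Ko-Koh-Lee \cite{CKKL}. In that method, a wave of frequency $\lambda$ on a time interval of length $T$ is localized to spatial intervals of length $\lambda T$, and its maximal function is bounded by a power of $\lambda^2T$. In our problem compact support makes all times $t\gg\lambda^{-1}$ irrelevant. What we need is a short-time estimate which, unlike those for $L^2$ data, detects that $f$ is spread out.

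\begin{thm}\label{short}
Let $\lambda^2T\ge1$ and $\operatorname{supp}\hat f\subset[-\lambda,\lambda]$. For every $\epsilon>0$,
\begin{equation}
\Big\|\sup_{0<t<T}|e^{it\Delta}f|\Big\|_{L^3(\R)}\le C_\epsilon(\lambda^2T)^{\frac16+\epsilon}\|f\|_{L^3(\R)} .
\end{equation}
\end{thm}

To prove Theorem \ref{short} we compare long and short time intervals at every scale by wave packet orthogonality, a tool also used in \cite{LWY}. We select a worst space-time box. Comparison with shorter boxes shows that the set where the solution is large is spread out. Comparison with narrower boxes shows that the directions of the wave packets are spread out. The Furstenberg set theorem of Ren-Wang \cite{RW} then forces that set to be evenly distributed among the wave packets. In this situation the refined decoupling inequality of Guth-Iosevich-Ou-Wang \cite{GIOW} gives the sharp bound.

The idea of combining Furstenberg estimates with refined decoupling is due to Wang-Wu \cite{WW}. The closest earlier work is that of Wu \cite{W}, who used this combination to improve the bilinear weighted $L^2$ estimate on one-dimensional sets, with applications to the Schr\"odinger maximal function. Those bounds do not reach the exponent $1/6$. We also borrow the use of local orthogonality from Guth-Maldague-Wang \cite{GMW}, branching functions in phase space from Cohen-Pohoata-Zakharov \cite{CPZ}, and the bootstrapping of a Frostman exponent from Orponen-Shmerkin-Wang \cite{OSW}. The counterexample uses arithmetic progressions of frequencies and times, as in Luc\`a-Rogers \cite{LR} and \cite{LWY}, with a quadratic phase added to keep the data small in $L^\infty$.

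\subsection{Related generalizations}

First we consider sequences of positive times $\{t_n\}\in\ell^{r,\infty}$, meaning that $\sup_{b>0}b^r\sharp\{n:t_n>b\}<\infty$.

\begin{thm}\label{seq}
Let $r>0$ and $\alpha_0=\min\{\frac r{3r+1},\frac16\}$. If $\{t_n\}\in\ell^{r,\infty}$ and $\alpha>\alpha_0$, then $e^{it_n\Delta}f\to f$ almost everywhere for every compactly supported $f\in C^\alpha(\R)$. For a suitable decreasing sequence in $\ell^{r,\infty}$, this fails for every $\alpha<\alpha_0$.
\end{thm}

Next we drop the support assumption. Rogers-Seeger \cite{RS} proved the following estimate for $p>4$, including the endpoint $s=1-2/p$. We obtain the critical exponent for all $p\ge2$.

\begin{thm}\label{global}
Let $2\le p<\infty$ and $s_0=\max\{\frac1p,1-\frac2p\}$. The estimate
\begin{equation}
\Big\|\sup_{0<t<1}|e^{it\Delta}f|\Big\|_{L^p(\R)}\le C\|f\|_{W^{s,p}(\R)}
\end{equation}
holds if $s>s_0$ and fails if $s<s_0$.
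\end{thm}

\begin{rem}
The table compares the critical exponents for convergence on the line. The first row is from \cite{C,DK,DS}. The second is from Theorems \ref{main}, \ref{counter} and \ref{seq}.
\end{rem}

\begin{center}
\begin{tabular}{c|c|c}
\hline
\textbf{Data}&\textbf{Continuous time}&\textbf{Times in $\ell^{r,\infty}$}\\
\hline
$H^s$&$1/4$&$\min\{r/(2r+1),\,1/4\}$\\
$C^\alpha$, compact support&$1/6$&$\min\{r/(3r+1),\,1/6\}$\\
\hline
\end{tabular}
\end{center}

\textbf{Conventions}: $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. When $R\to\infty$, $A\lessapprox B$ means $A\le R^{o(1)}B$, and a quantity is \emph{negligible} if it is $O(R^{-M})$ for every $M$. The concentric dilate of a parallelogram $c$ by a factor $L$ is $Lc$. Shannon entropy and mutual information are denoted by $\HH$ and $\II$.

\section{Proof of Theorems \ref{main}, \ref{max}, \ref{seq} and \ref{global}}

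In this section we assume Theorem \ref{short}. Write $f=\sum_{k\ge0}f_k$ with $f_k=P_kf$, a smooth Littlewood-Paley decomposition.

\medskip
\textbf{Proof of Theorem \ref{max} and Theorem \ref{main}.}
Let $k\ge1$ and $t\ge C_0A2^{-k}$, with $C_0$ a large constant. Integration by parts shows that the kernel of $e^{it\Delta}P_k$ is $O(2^{-k})$ on $[-2A,2A]$. So these times contribute $O(2^{-k}\|f\|_1)$ on $(-A,A)$. For the remaining times, and for $k=0$, we use Theorem \ref{short}. This gives
\[
\Big\|\sup_{0<t<1}|e^{it\Delta}f_k|\Big\|_{L^3(-A,A)}\lesssim_{A,\epsilon}2^{k(\frac16+\epsilon)}\|f_k\|_3+2^{-k}\|f\|_1 .
\]
The right side is summable when $s>1/6+\epsilon$, which proves Theorem \ref{max}. Moreover, for almost every $x\in(-A,A)$ the series $\sum_ke^{it\Delta}f_k(x)$ converges uniformly in $t\in[0,1)$, and its terms are continuous in $t$. For $t>0$ its sum is $e^{it\Delta}f(x)$, because $\sum f_k=f$ in $L^1$. Since $A$ is arbitrary, Theorem \ref{main} follows.

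\medskip
\textbf{Proof of Theorem \ref{seq}.}
We prove convergence here and sharpness in Section \ref{sec:counter}. By Theorem \ref{main} we may assume $r<1/3$. Choose $\alpha_0<s<\alpha$, so that $\|f_k\|_2+\|f_k\|_3\lesssim2^{-ks}$. As in \cite{DS,LWY}, we split the sequence at $T=2^{-2k/(3r+1)}$. There are $O(T^{-r})$ times $t_n\ge T$, and Plancherel's theorem applies to each of them. Theorem \ref{short} handles the others. Hence for every unit interval $U$,
\[
\Big\|\sup_n|e^{it_n\Delta}f_k|\Big\|_{L^2(U)}\lesssim\big(T^{-r/2}+(2^{2k}T)^{\frac16+\epsilon}\big)2^{-ks}\lesssim2^{k(\alpha_0+2\epsilon-s)} .
\]
For small $\epsilon$ this is summable, and we conclude as before.

\medskip
\textbf{Proof of Theorem \ref{global}.}
Put $\lambda=2^k$. For $0<t<1$ the kernel of $e^{it\Delta}P_k$ decays rapidly when $|x|\gg\lambda$, and its $L^1$ norm is $O(\lambda)$. So the maximal operator $\sup_{0<t<1}|e^{it\Delta}P_kf|$ has norm $O(\lambda)$ on $L^\infty$. It has norm $O(\lambda^{1/2})$ on $L^2$, by the $\dot H^{1/4}\to L^4$ estimate of \cite{KPV} and H\"older's inequality on intervals of length $\lambda$. By Theorem \ref{short} it has norm $O(\lambda^{1/3+\epsilon})$ on $L^3$. Interpolation gives the estimate for $s>s_0$.

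Necessity follows from two standard examples. Let $0\le\hat\phi\in C_c^\infty(1,2)$ be nonzero. If $\hat f(\xi)=\hat\phi(\xi-\lambda)$, then $\|f\|_{W^{s,p}}\sim\lambda^s$ and the maximal function is $\gtrsim1$ on an interval of length $\sim\lambda$. Thus $s\ge1/p$. If $\hat f(\xi)=e^{-i\xi^2/2}\hat\phi(\xi/\lambda)$, then $\|f\|_{W^{s,p}}\lesssim\lambda^{s+1/p}$ by stationary phase, and $|e^{i\Delta/2}f|\gtrsim\lambda$ on an interval of length $\sim\lambda^{-1}$. Thus $s\ge1-2/p$.

\section{Proof of Theorem \ref{short}}

We use two known results. The first is refined decoupling, in the form obtained from \cite[Theorem 4.2]{GIOW} by pigeonholing the norms and summing over balls of radius $K^2$.

\begin{thm}\label{dec}
Let $K\to\infty$ and $L=K^{o(1)}$. Partition a fixed compact piece of the parabola into arcs of length $\sim K^{-1}$. For each arc, tile the plane by $K\times K^2$ parallelograms $c$ whose long side is normal to it. Suppose that $F_c$ is negligible outside $Lc$, and has Fourier support in the $O(K^{-2})$-neighborhood of a fixed dilate of the arc of $c$. Let $\mathcal W$ be a family of $K^{O(1)}$ tiles, and let $Y$ be a union of $K$-squares, each meeting at most $n$ of the sets $Lc$, $c\in\mathcal W$. Then, up to a negligible error,
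\[
\Big\|\sum_{c\in\mathcal W}F_c\Big\|_{L^6(Y)}^6\le K^{o(1)}n^2\sum_{c\in\mathcal W}\|F_c\|_6^6 .
\]
\end{thm}

The second is the Furstenberg set theorem \cite[Theorem 4.1]{RW}. A family $\mathcal P$ of $\delta$-squares or $\delta$-intervals is a $(\delta,s,C)$-set if every ball of radius $\rho\ge\delta$ meets at most $C\rho^s\sharp\mathcal P$ of its members. Put
\[
\Phi(s_1,s_2)=\min\Big\{s_2,\frac{s_1+s_2}2,1\Big\}.
\]

\begin{thm}\label{furst}
Let $0<s_1\le1$, $0<s_2\le2$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $(\delta,s_2,\delta^{-\eta})$-set of dyadic squares in $[0,1]^2$. Suppose that each $p\in\mathcal P$ meets all the members of a family $\mathcal T(p)$ of $\sim M$ dyadic $\delta$-tubes, whose slopes form a $(\delta,s_1,\delta^{-\eta})$-set. Then $\sharp\bigcup_p\mathcal T(p)\ge\delta^{-\Phi(s_1,s_2)+\epsilon}M$.
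\end{thm}

We restate this in terms of information.

\begin{lem}\label{info}
Let $\delta\to0$, and take logarithms to base $1/\delta$. Let $(p,\TT)$ be a random pair consisting of a $\delta$-square in $[0,1]^2$ and a $\delta$-tube meeting it. Assume that, conditionally on any value of $p$, the slope of $\TT$ lies in any given interval of length $\rho\ge\delta$ with probability at most $\delta^{-o(1)}\rho^{s_1}$, where $0<s_1\le1$.

\emph{(i)} If $p$ meets each ball of radius $\rho\ge\delta$ with probability at most $\delta^{-o(1)}\rho^{s_2}$, where $0<s_2\le2$, then $\II(p;\TT)\ge\Phi(s_1,s_2)-o(1)$.

\emph{(ii)} If that probability is at most $A\rho$, where $A\ge1$, then $\II(p;\TT)\ge\frac{1+s_1}2-\log A-o(1)$.
\end{lem}

\begin{proof}
(i) Suppose $\II(p;\TT)\le\Phi-2\epsilon$. The random variable $\log(\PP(\TT\mid p)/\PP(\TT))$ has mean $\II(p;\TT)$, and its negative part has mean $o(1)$. So with probability $\gtrsim\epsilon$ we have
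\[
\PP(\TT)\ge\delta^{\Phi-\epsilon}\,\PP(\TT\mid p).
\]
By pigeonholing, this event contains an event $G$ of probability $\delta^{o(1)}$ on which $\PP(p)$ is constant up to a factor $2$ and $\PP(\TT\mid p)\sim1/M$. Keep the squares with $\PP(G\mid p)\ge\PP(G)/2$. They form a $(\delta,s_2,\delta^{-o(1)})$-set. Each is paired in $G$ with $\delta^{o(1)}M$ tubes, whose slopes form a $(\delta,s_1,\delta^{-o(1)})$-set. The total number of these tubes is $O(M\delta^{-\Phi+\epsilon})$, which contradicts Theorem \ref{furst}.

(ii) Choose $\lceil A\rceil$ vectors $b_i$ independently and uniformly in $\delta\mathbb Z^2\cap[0,1]^2$. For a dyadic square $Q$ of side $\rho$, the quantities $\PP(p+b_i\subset Q)/(A\rho)$ are independent and bounded, and their sum has mean $O(\rho)$. By Chernoff's inequality we can fix the $b_i$ so that this sum is at most $\delta^{-o(1)}$ for every $Q$. Let $b$ be uniform among the $b_i$ and independent of $(p,\TT)$. Then, after a dilation by a constant, (i) applies to $(p+b,\TT+b)$ with $s_2=1$. Finally $\II(p+b;\TT+b)\le\II(p;\TT)+\log\lceil A\rceil$.
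\end{proof}

\textbf{Proof of Theorem \ref{short}.}
By scaling we may take $\lambda=1/2$ and $T=R\ge1$. Fix $\varphi\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$, and put $u(x,t)=e^{it\Delta}\varphi(D)f(x)$. For $0<t<R$ the kernel is $O(|x|^{-M})$ when $|x|\ge4R$. Summing over intervals of length $R$, it is enough to prove
\[
\Big\|\sup_{0<t<R}|u|\Big\|_{L^3(0,R)}\le C_\epsilon R^{\frac16+\epsilon}
\]
for all $f$ supported in $[-5R,5R]$ with $\|f\|_3=1$. Note that $|u|\lesssim\|f\|_2\lesssim R^{1/6}$.

Suppose that this fails. By dyadic pigeonholing there is $\epsilon_0\in(0,1)$ such that, along a sequence $R\to\infty$, we have a height $h$, a set $X\subset(0,R)$ and a measurable $t:X\to(0,R)$ with
\begin{equation}\label{bad}
|u(x,t(x))|\ge h\quad(x\in X),\qquad h^3|X|\ge R^{\frac12+\epsilon_0}.
\end{equation}
We derive a contradiction in five steps.

\medskip
$\bullet$ \textbf{Wave packets at all scales.}

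Fix a large integer $J$. Enlarging $R$ slightly, write $R=K^{2J}$ with $K$ an integer. Let $L=R^{\eta(R)}$, where $\eta(R)\to0$ slowly enough that the Schwartz tails below are negligible at relative distance $L$, and that $(\log R)^{1/\eta}\lessapprox1$.

For $0\le j\le J$, divide $[-1,1]$ into $K^j$ equal intervals $\tau$, the \emph{arcs of level $j$}, with centers $\xi_\tau$. Decompose $\varphi$ smoothly as a sum of functions $\varphi_\tau$ supported in $2\tau$, where $\tau$ has level $J$. Put $u_\tau=e^{it\Delta}\varphi_\tau(D)f$ for these arcs. For an arc $\tau$ of lower level, let $u_\tau$ be the sum of the $u_{\tau'}$ over the arcs $\tau'\subset\tau$ of level $J$.

For $2j\le i\le2J$, a \emph{$(j,i)$-box} is an arc $\tau$ of level $j$ together with a parallelogram
\[
\{(x,t):\ x+2\xi_\tau t\in K^{i-j}[k,k+1),\ \ t\in K^i[l,l+1)\},\qquad k,l\in\mathbb Z .
\]
A \emph{cell of level $j$} is a $(j,2j)$-box. For each arc $\tau$, take a partition of unity $\{\psi_c\}$ adapted to its cells, consisting of nonnegative Schwartz functions whose Fourier supports lie in the dual parallelogram. Put
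\[
u_c=\psi_cu_\tau,\qquad a(c)=\|u_c\|_\infty .
\]
A cell $c'$ of level $j+1$ is a \emph{child} of a cell $c$ of level $j$ if its arc lies in the arc of $c$ and $c\subset L^2c'$. A cell has $\lessapprox1$ children with any given arc, and $\lessapprox K^3$ parents. If $\mathcal B$ is a family of cells of level $j+1$ and $\tau$ has level $j$, let $F^{\mathcal B}_\tau$ be the sum of the $u_{c'}$ over those $c'\in\mathcal B$ whose arc lies in $\tau$. If $c$ has arc $\tau$, only the children of $c$ contribute more than a negligible amount to $\psi_cF_\tau^{\mathcal B}$.

We construct a random chain $z,c_0,c_1,\dots,c_J$. Let $z=(x,t(x))$ with $x$ uniform in $X$. By \eqref{bad} we can choose a cell $c_0=c_0(x)$ of level $0$ with $z\in Lc_0$ and $a(c_0)\gtrapprox h$. After conditioning on an event of probability $\gtrapprox1$, the following holds for $j=0$, with $a_0\gtrapprox h$:
\begin{equation}\label{ind}
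c_j\in\CC_j,\qquad a(c)\sim a_j\ \text{ and }\ \PP(c_j=c)\lessapprox N_j^{-1}\ \text{ for }c\in\CC_j,\qquad N_j:=\sharp\CC_j .
\end{equation}

Given \eqref{ind}, we claim that there are a family $\CC_j'\subset\CC_j$ of probability $\gtrapprox1$, a family $\CC_{j+1}$ of cells with $a(c')\sim a_{j+1}$, and a number $n_j\ge1$, with two properties.
\begin{itemize}
\item[(A)] Each $c\in\CC_j'$ has $\sim n_j$ children in $\CC_{j+1}$, and $\|\psi_cF_\tau^{\CC_{j+1}}\|_\infty\gtrapprox a_j$, where $\tau$ is the arc of $c$.
\item[(B)] Each $c'\in\CC_{j+1}$ has $\lessapprox n_jN_j/N_{j+1}$ parents in $\CC_j'$.
\end{itemize}
Property (A) implies $a_j\lessapprox n_ja_{j+1}$ and $n_j\lessapprox K$. So inductively $a_j\gtrapprox hK^{-j}$, and cells with $a(c')\le R^{-10}$ can be ignored.

To prove the claim, sort the children by the dyadic size of $a(c')$. The triangle inequality and pigeonholing give a triple $(\mathcal A,\mathcal B,n)$ which satisfies (A) in place of $(\CC_j',\CC_{j+1},n_j)$. Now sort $\mathcal B$ by the dyadic size of the number of parents in $\mathcal A$, discarding cells with no such parent. The same argument gives one class $\mathcal B^*$, a subfamily $\mathcal A^*\subset\mathcal A$ and a number $n^*\lesssim n$ which satisfy (A), with a logarithmic loss. Counting parent-child pairs shows that each cell of $\mathcal B^*$ has $O(nN_j/\sharp\mathcal B^*)$ parents in $\mathcal A$. If $n^*\ge n/L$, this is (B). Otherwise we repeat the procedure with $(\mathcal A^*,\mathcal B^*,n^*)$. It stops after $O(1/\eta)$ rounds, and the claim follows.

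We condition on $c_j\in\CC_j'$, and choose $c_{j+1}$ uniformly among the children of $c_j$ in $\CC_{j+1}$. By (B), \eqref{ind} holds for $j+1$. This completes the construction. Observe that $z\in R^{o(1)}c_j$ for every $j$.

\medskip
$\bullet$ \textbf{Orthogonality and decoupling.}

The constructive interference at step $j$ is measured by
\[
\gamma_j=\max\Big\{1,\frac{a_j^2}{n_ja_{j+1}^2}\Big\}.
\]
Group the cells of level $j$ into \emph{strips}, each consisting of $K$ adjacent cells with the same arc and the same time interval. We claim that
\begin{gather}
\gamma_j\lessapprox n_j\lessapprox K,\label{ga}\\
\text{each strip contains }\lessapprox K/\gamma_j\text{ cells of }\CC_j',\label{gb}\\
\gamma_j^3\,n_jN_j\lessapprox K^3N_{j+1}.\label{gc}
\end{gather}
We have already seen \eqref{ga}. If $\gamma_j=1$, then \eqref{gb} is trivial. In that case \eqref{gc} follows by counting parent-child pairs, since $\sharp\CC_j'\gtrapprox N_j$.

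Let $\gamma_j>1$. For each arc $\tau$ of level $j$, rescale so that its cells become unit squares. Their children become $K\times K^2$ tiles, and the strips become $K\times1$ rectangles. Write $F=F_\tau^{\CC_{j+1}}$. By (A) and Bernstein's inequality,
\[
\|\psi_cF\|_2\gtrapprox a_j,\qquad\|\psi_cF\|_6\gtrapprox a_j\qquad(c\in\CC_j'\text{ with arc }\tau).
\]
Suppose that a strip $S$ contains a cell $c\in\CC_j'$. Any $c'$ for which $Lc'$ meets $LS$ is a child of $c$, so only $O(n_j)$ terms of $F$ matter on $LS$. Their spatial frequencies lie in intervals of length $O(K^{-1})$ with overlap $\lessapprox1$. Local orthogonality at each fixed time gives $\int_{LS}|F|^2\lessapprox Kn_ja_{j+1}^2$, which proves \eqref{gb}.

Similarly, a $K$-square meeting $Lc$, where $c\in\CC_j'$, meets only $O(n_j)$ of the sets $Lc'$. Apply Theorem \ref{dec} to the union of these squares, and sum over $\tau$. We obtain $N_ja_j^6\lessapprox n_j^2N_{j+1}K^3a_{j+1}^6$, which is \eqref{gc}.

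\medskip
$\bullet$ \textbf{Entropy inequalities.}

From now on logarithms and entropies are to base $R$. For $v=j/(2J)$ and $y=i/(2J)$ with $2v\le y\le1$, let $\tau_v$ be the arc of $c_j$. Let $B_{v,y}$ be the $(j,i)$-box with arc $\tau_v$ which contains $z$. It has length $R^y$ and width $R^{y-v}$, and we denote its time interval by $t_{[y]}$. We say that one random variable \emph{determines} another if it leaves $\lessapprox1$ possibilities for it. For example, $c_j$ and $B_{v,2v}$ determine each other.

We condition once more, on an event of probability $\gtrapprox1$, to make each of the variables $B_{v,y}$ and $(B_{v,y},\tau_w)$, $w\ge v$, \emph{uniform}. This means that all its values of positive probability are equally likely, up to a factor $R^{o(1)}$. To achieve it, first pigeonhole the dyadic sizes of the probabilities of the values. Then repeatedly delete any value which has retained less than a small $R^{-o(1)}$ fraction of its original probability. Each value is deleted at most once, so with a small enough threshold half of the event survives.

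Define
\begin{gather*}
\nu(v)=\sum_{k<j}\log n_k,\qquad g(v)=\sum_{k<j}\log\gamma_k,\\
m(v,y)=\log|X|+\nu(v)-\HH(B_{v,y}),\qquad\Lambda(2v)=g(v)+m(v,2v)-v .
\end{gather*}
Thus $R^{m(v,y)}$ is the amount of $X$ seen by a typical box in its own direction. For $0\le d\le y/2-v$, put
\[
B=B_{v,y},\qquad p=B_{v,y-d},\qquad\TT=B_{v+d,y}.
\]
When $B$ is rescaled to the unit square, $p$ becomes an $R^{-d}$-square and $\TT$ becomes an $R^{-d}$-tube meeting it. Set
\[
\sigma(v,y,d)=\HH(p\mid B)=m(v,y)-m(v,y-d),\qquad\iota(v,y,d)=\II(p;\TT\mid B).
\]

In the rest of this step, all relations hold up to errors $o(1)$. All our conditionings together change the law of the chain by a density $\lessapprox1$, hence by relative entropy $o(1)$. Before conditioning, each possible arc of $c_{j+1}$ has probability $\lessapprox1/n_j$ given the past. Therefore, for $w\ge v$,
\begin{equation}\label{past}
\HH(c_{j+1}\mid z,c_0,\dots,c_j)\ge\log n_j,\qquad\HH(\tau_w\mid z,\tau_v)\ge\nu(w)-\nu(v).
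\end{equation}
Also $\HH(c_j)=\log N_j$, by \eqref{ind}. We now prove the following inequalities, in which $w\ge v$:
\begin{align}
&m(v,y)\le y,\label{e1}\\
&0\le g(w)-g(v)\le\nu(w)-\nu(v)\le w-v,\label{e2}\\
&3\big(g(w)-g(v)\big)\le3(w-v)-m(w,2w)+m(v,2v),\label{e3}\\
&\iota(v,y,d)\le m(v,y)-m(v+d,y),\label{e4}\\
&\Lambda(y)-\Lambda(y-d)\le\sigma(v,y,d)-\iota(v,y,d),\label{e5}\\
&3\Lambda(1)\ge m(v,1)+v-\nu(v)+2\epsilon_0 .\label{e6}
\end{align}

A box of length $R^y$ projects to an $x$-interval of length $O(R^y)$. So each value of $B_{v,y}$ has probability $\lessapprox R^{y-\nu(v)}/|X|$, which gives \eqref{e1}. Inequalities \eqref{e2} and \eqref{e3} follow by summing the logarithms of \eqref{ga} and \eqref{gc}. Since $\TT$ determines $B$, and $\HH(\TT\mid p)\ge\nu(v+d)-\nu(v)$ by \eqref{past}, we have
\[
\iota=\HH(\TT)-\HH(B)-\HH(\TT\mid p)\le m(v,y)-m(v+d,y).
\]
This is \eqref{e4}.

Inequality \eqref{e5} compares long and short time intervals. Write $t_*=t_{[y-d]}$. Consider a level $j$ with $y-d\le j/J$, and let $S_j$ be the strip containing $c_j$. The pair $(c_{j+1},t_*)$ determines $S_j$. By \eqref{gb} and \eqref{past},
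\[
\HH(c_j,t_*)\le\HH(S_j,t_*)+\log(K/\gamma_j),\qquad\HH(S_j,t_*)+\log n_j\le\HH(c_{j+1},t_*).
\]
Sum these over $y-d\le j/J<y$. At the first of these levels $c_j$ determines $t_*$, so we obtain
\[
\Lambda(y)-\Lambda(y-d)\le\HH(t_*\mid B_{y/2,y}).
\]
Since $B_{y/2,y}$ determines $\TT$, the right side is at most $\HH(p\mid\TT)=\sigma-\iota$. This proves \eqref{e5}.

For \eqref{e6} we use the assumption $\|f\|_3=1$. If $c$ is a value of $c_J$ with arc $\tau$, the standard kernel bound for $u_\tau$ gives
\[
a_J^2R^{1/2}\lessapprox\int_{U_c}|\varphi_\tau(D)f|^2 .
\]
Here $U_c$ is an interval of length $R^{1/2+o(1)}$ around the point where the axis of $c$ meets $\{t=0\}$. For a value $B$ of $B_{v,1}$, let $E(B)$ be $a_J^2R^{1/2}$ times the number of values of $c_J$ which occur together with $B$. The base $B\cap\{t=0\}$ belongs to a fixed partition of $\R$ into intervals $U$ of length $R^{1-v}$, and boxes with the same base have different arcs. By orthogonality of the $\varphi_\tau(D)f$ and H\"older's inequality, up to negligible errors,
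\[
\sum_{B\text{ with base }U}E(B)\lessapprox\int_{\widetilde U}|f|^2\lessapprox R^{\frac{1-v}3}\|f\|^2_{L^3(\widetilde U)},\qquad\widetilde U=R^{o(1)}U .
\]
Hence $\sum_BE(B)^{3/2}\lessapprox R^{(1-v)/2}$. Using H\"older's inequality again, together with uniformity, we get
\[
3\log(a_J^2R^{1/2}N_J)\le\HH(B_{v,1})+1-v .
\]
On the other hand $g(1/2)\ge\log(a_0^2/a_J^2)-\nu(1/2)$, and so
\[
\Lambda(1)\ge\log(h^2|X|)-\log(a_J^2R^{1/2}N_J).
\]
These two bounds and \eqref{bad} give \eqref{e6}.

\medskip
$\bullet$ \textbf{Passage to the limit.}

Now let $J\to\infty$ so slowly with $R$ that all the errors above still tend to zero. Changing a parameter by one grid step changes each entropy by $O(1/J)$. By the Arzel\`a-Ascoli theorem, along a subsequence $\nu,g,m,\Lambda,\sigma,\iota$ converge uniformly to Lipschitz functions, for which we keep the same names. They satisfy \eqref{e1}--\eqref{e6} exactly, and $\iota\ge0$. On the triangle $0\le2v\le y\le1$, define the continuous functions
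\[
q(v,y)=\max_{2v\le y'\le y}\big(m(v,y')-y'\big),\qquad P(v,y)=\max_{v\le w\le y/2}\Big(q(w,y)+\frac w2\Big).
\]
The function $P$ is nonincreasing in $v$ and nondecreasing in $y$.

Let $0<d\le y/2-v$, and suppose that for some $s_1>0$,
\begin{equation}\label{frost}
\nu(v+d')-\nu(v)\ge s_1d'\qquad(0\le d'\le d).
\end{equation}
We apply Lemma \ref{info} with $\delta=R^{-d}$, conditionally on each value of $B$. By uniformity and \eqref{past}, each value of $\tau_{v+d'}$ has probability at most $R^{-s_1d'+o(1)}$ given $p$. So the hypothesis on slopes holds. Also, each value of $B_{v,y-d'}$ has probability $R^{-\sigma(v,y,d')+o(1)}$ given $B$. Part (i) therefore shows, for $0<s_2\le2$, that
\begin{equation}\label{f1}
\sigma(v,y,d')\ge s_2d'\ \text{ for all }d'\le d\quad\Longrightarrow\quad\iota(v,y,d)\ge\Phi(s_1,s_2)\,d .
\end{equation}
Part (ii) applies with $A=R^{q(v,y)+y-m(v,y)+o(1)}$. Together with \eqref{e4}, it gives
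\[
m(v+d,y)-y\le q(v,y)-\frac{1+s_1}2d .
\]
The same argument works for each length $y'\in[2(v+d),y]$. So \eqref{frost} implies
\begin{equation}\label{f2}
q(v+d,y)\le q(v,y)-\frac{1+s_1}2d .
\end{equation}

\medskip
$\bullet$ \textbf{The worst box.}

We claim that, throughout the triangle,
\begin{equation}\label{claim}
\Gamma(v,y):=3\big(\Lambda(y)-g(v)\big)-m(v,y)-2P(v,y)\le0 .
\end{equation}
The definitions give $\Gamma(v,2v)=0$. If \eqref{claim} fails, then for some $\omega>0$ the function $\Gamma(v,y)-\omega(y-2v)$ has a positive maximum. Fix a point $(v,y)$ where it is attained. Then $d_0:=y/2-v>0$. Abbreviate $\sigma(d)=\sigma(v,y,d)$ and $\iota(d)=\iota(v,y,d)$. Taking infima over $0<d\le d_0$, put
\[
\kappa=\inf\frac{\iota(d)}d\ge0,\qquad s_1=\inf\frac{\nu(v+d)-\nu(v)}d\in[0,1],\qquad s_2=\inf\frac{\sigma(d)}d\in[0,2].
\]

First compare $(v,y)$ with the shorter box $(v,y-d)$. By maximality, the monotonicity of $P$ and \eqref{e5},
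\[
\sigma(d)+\omega d\le3\big(\Lambda(y)-\Lambda(y-d)\big)\le3\sigma(d)-3\iota(d).
\]
Therefore
\begin{equation}\label{b1}
2s_2\ge3\kappa+\omega .
\end{equation}

Next compare $(v,y)$ with the narrower box $(v+d,y)$. We have $P(v,y)-P(v+d,y)\ge s_1d/2$. This follows from \eqref{f2} if $s_1>0$, and from monotonicity if $s_1=0$. By \eqref{e2}, maximality and \eqref{e4},
\[
3\big(\nu(v+d)-\nu(v)\big)\ge3\big(g(v+d)-g(v)\big)\ge\iota(d)+s_1d+2\omega d .
\]
Therefore
\begin{equation}\label{b2}
2s_1\ge\kappa+2\omega .
\end{equation}

By \eqref{b1} and \eqref{b2}, the numbers $s_1$ and $s_2$ are positive, and both $s_2$ and $(s_1+s_2)/2$ are strictly larger than $\kappa$. But \eqref{f1} gives $\kappa\ge\Phi(s_1,s_2)$. This forces $\kappa\ge1$. By \eqref{e4} we conclude that
\[
m(y/2,y)\le m(v,y)-d_0 .
\]
Now we use the decoupling inequality \eqref{e3}, with $w=y/2$:
\[
3\big(\Lambda(y)-g(v)\big)\le2m(y/2,y)+m(v,2v)-3v\le2m(v,y)-y+m(v,2v)-v .
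\]
It follows that
\[
\Gamma(v,y)\le\Big(m(v,y)-y+\frac v2\Big)+\Big(m(v,2v)-2v+\frac v2\Big)-2P(v,y)\le0 .
\]
This contradicts the positivity of the maximum, and proves \eqref{claim}.

Finally, put $s_1=\epsilon_0/2$, and let $v$ minimize $\nu(v)-s_1v$ on $[0,1/2]$. Then $\nu(v)\le\epsilon_0/4$, and \eqref{frost} holds for $d=1/2-v$. Since $q\le0$ by \eqref{e1}, inequality \eqref{f2} gives $P(v,1)\le v/2$. So \eqref{claim} and \eqref{e2} yield
\[
3\Lambda(1)\le m(v,1)+v+3\nu(v).
\]
Comparing with \eqref{e6}, we get $2\epsilon_0\le4\nu(v)\le\epsilon_0$. This contradiction completes the proof of Theorem \ref{short}.\hfill$\square$

\section{A counterexample: Theorem \ref{counter}}\label{sec:counter}

We prove Theorem \ref{counter} and the sharpness of Theorem \ref{seq} together. Since $\ell^{1/3,\infty}\subset\ell^{r,\infty}$ for $r\ge1/3$, we may assume $0<r\le1/3$. Then $\alpha_0=r/(3r+1)$, and Theorem \ref{counter} corresponds to $r=1/3$. For a large integer $N$, put
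\[
D=10^5N^{\frac{1+r}{2r}},\qquad\lambda=2ND,\qquad T=400ND^{-2}.
\]
Then $\lambda^{\alpha_0}\sim N^{1/2}$, $N\sim T^{-r}$ and $\lambda T\le1/100$. Consider the block of times
\[
t_j=2\pi D^{-2}(j+N^{-1}),\qquad1\le j\le50N,
\]
which lies in $[2D^{-2},T]$.

\begin{lem}\label{block}
There is a smooth function $G$, supported in $[-3,3]$, with the following properties.

\emph{(i)} $\|G\|_{C^\alpha}\lesssim\lambda^\alpha N^{-1/2}$ for $0\le\alpha<1$.

\emph{(ii)} For each $x\in[-1,1]$ there is $j$ such that $|e^{it\Delta}G(x)|\ge1/2$ whenever $|t-t_j|\le\lambda^{-2}/100$.

\emph{(iii)} $|e^{it\Delta}G(x)|\lesssim(tD)^{-1}$ if $|x|\le1$ and $2/D\le t\le1$.
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(-3,3)$ equal $1$ on $[-2,2]$. Put $\xi_k=D(k+\frac1{100N})$ and
\[
G(x)=\frac{\chi(x)}N\sum_{k=1}^Ne^{i\xi_kx-2\pi ik^2/N}.
\]
By van der Corput's second derivative test, the sum is $O(N^{1/2})$ uniformly in $x$. Its frequencies lie in $[0,\lambda]$, so (i) follows from Bernstein's inequality.

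Galilean invariance gives
\[
e^{it\Delta}G(x)=\frac1N\sum_{k=1}^Ne^{i\xi_kx+it\xi_k^2-2\pi ik^2/N}\,(e^{it\Delta}\chi)(x+2t\xi_k).
\]
Since $|e^{it\Delta}\chi(y)|\lesssim|y|^{-1}$ for $0\le t\le1$, this implies (iii).

For $|x|\le1$ and $0\le t\le2T$, the last factor in each term is $1+O(T)$. At $t=t_j$ the $k$-th phase equals
\[
k\Big(Dx+\frac{\pi(j+N^{-1})}{25N}\Big)
\]
modulo $2\pi$, apart from a term independent of $k$. We can choose $1\le j\le50N$ so that the bracket is within $\pi/(25N)$ of $2\pi\mathbb Z$. Moving $t$ by at most $\lambda^{-2}/100$ changes each phase by at most $1/100$. All the phases are then within $1/5$ of a common value, and (ii) follows.
\end{proof}

Apply the lemma to a rapidly increasing sequence $N_m$, and attach the index $m$ to the corresponding objects. We require that
\[
N_{m+1}\ge2N_m,\qquad T_{m+1}<D_m^{-2},\qquad D_{m+1}\ge4^mD_m^2 .
\]
Since the $G_l$ are smooth, we can also require that
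\[
\sum_{l<m}l\,\|e^{it\Delta}G_l-G_l\|_\infty\le1\qquad(0\le t\le2T_m).
\]
Put $f=\sum_{m\ge1}mG_m$. By (i), $f\in C^\alpha$ for every $\alpha<\alpha_0$, and $f$ is supported in $[-3,3]$. The series converges in $L^1$, so for $t>0$ we may apply $e^{it\Delta}$ term by term.

Fix $x\in[-1,1]$, and let $t$ be any time given by (ii) for $G_m$. Then $D_m^{-2}\le t\le2T_m$. The terms with $l<m$ contribute $O(1)$, by our last requirement. The terms with $l>m$ contribute $O(\sum_ll4^{-l})$, by (iii). Hence
\[
|e^{it\Delta}f(x)|\ge\frac m2-O(1).
\]
For $n=\lceil1/t_j\rceil$ we have $|1/n-t_j|\le T_m^2\le\lambda_m^{-2}/100$. So $t$ may be taken of the form $1/n$, and Theorem \ref{counter} follows.

We may also take $t=t_j$, so the means diverge along the decreasing sequence formed by all the blocks. Given $0<b<T_1$, let $m$ be the largest index with $T_m>b$. The number of terms of this sequence exceeding $b$ is at most
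\[
\sum_{l\le m}50N_l\lesssim N_m\sim T_m^{-r}\le b^{-r}.
\]
Thus the sequence belongs to $\ell^{r,\infty}$, and the proof of Theorem \ref{seq} is complete.

\end{document}
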